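# Modularity of Kudla–Rapoport divisors for every CM field and every hermitian lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** He, Shi and Yang, completing work of Bruinier, Howard, Kudla, Rapoport and Yang, proved that the generating series of arithmetic Kudla–Rapoport divisors is modular for self-dual lattices over imaginary quadratic fields of odd discriminant. We prove modularity for every CM field and every hermitian lattice, with explicit level and character and without inverting any prime.

## 1. Introduction

### 1.1. Previous results

Kudla [Ku1] asked whether special divisors on integral models of Shimura varieties, equipped with Green functions, are the coefficients of a modular form. For unitary groups of signature $(n-1,1)$, the best results known to me are the following.

- For self-dual lattices over imaginary quadratic fields of odd discriminant, modularity was proved in [BHKRY] for $n\ge3$ and in [HSY] for $n=2$.
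- Qiu [Qiu] treats proper Shimura varieties over CM fields that are tamely ramified, or Galois, or contain an imaginary quadratic field. His lattices have smooth models at the base level, and he allows deeper level at split places. He uses S. Zhang's admissible extensions [SZ] of the generic divisors.
- Mihatsch–Zhang [MZ] and Z. Zhang [ZZ] prove modularity statements for intersection numbers with certain $1$-cycles, at self-dual and maximal parahoric level.

For orthogonal groups over $\mathbb Q$, Howard and Madapusi Pera [HM] prove modularity after inverting the primes at which the lattice is not maximal.

### 1.2. Setting

Let $F$ be any CM field, $F_0$ its maximal totally real subfield, $d=[F_0:\mathbb Q]$, and $\eta$ the quadratic character of $F/F_0$. Let $O$ and $\mathfrak d$ be the ring of integers and the different of $F_0$. For $\tau\in\mathbb H^d$ put $v=\operatorname{Im}\tau$, $\operatorname{Nm}\tau=\prod\tau_j$ and $q^\xi=\exp(2\pi i\sum\xi_j\tau_j)$.

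A *pair* of rank $n$ consists of polarized abelian schemes $(A_0,\lambda_0)$ and $(A,\lambda)$, of dimensions $d$ and $nd$, with $O_F$-actions on which the Rosati involutions are complex conjugation. At every complex point, $A$ must have signature $(n-1,1)$ at one element of the CM type of $A_0$, and $(n,0)$ at the others. The polarizations have arbitrary degree. At a complex point $z$ put
$$L=L_z=\operatorname{Hom}_{O_F}(H_1(A_0,\mathbb Z),H_1(A,\mathbb Z)),\qquad Q(x)=\lambda_0^{-1}x^\vee\lambda x\in F_0 .$$
We assume that $L$ is *even*, meaning $Q(L)\subset\mathfrak d^{-1}$. This is automatic if $\lambda_0$ is principal, and can always be arranged by scaling $\lambda$. Let $L^\vee$ be the dual lattice for the quadratic form $\operatorname{Tr}_{F_0/\mathbb Q}Q$. The *level* of $L$ is
$$\mathfrak n=\{c\in O: cQ(L^\vee)\subset\mathfrak d^{-1}\}.$$
On $\Gamma_0(\mathfrak n)\subset \mathrm{SL}_2(O)$ we have the usual theta character $\chi(\gamma)=\prod_{\mathfrak p\mid\mathfrak n}\eta_{\mathfrak p}(a)^n$, where $a$ is the upper left entry of $\gamma$.

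Let $n\ge2$. An *integral model* is a connected normal Deligne–Mumford stack $S$, flat over $\mathbb Z$ and projective over the moduli stack of polarized $(A_0,A)$ with $O_F$-action. Its generic fibre $X$ must be finite étale over the locus where the signature condition holds. Thus $X$ is a finite étale cover of a component of a unitary Shimura variety as in [RSZ].

Write $\operatorname{Fil}A_0=\ker(H_1^{\rm dR}(A_0)\to\operatorname{Lie}A_0)$. We require that
$$\mathcal T=\mathcal Hom_{O_F\otimes\mathcal O_S}(\operatorname{Fil}A_0,\operatorname{Lie}A)\subset \mathcal Hom_{\mathcal O_S}(\operatorname{Fil}A_0,\operatorname{Lie}A)$$
be a line subbundle. This holds for the Krämer model, where $\mathcal T$ is the bundle $\Omega^{-1}$ of [Ho, HSY]. It can always be achieved by normalizing the closure of $X$ in the projective bundle of lines in the right-hand side.

For totally positive $\xi\in F_0$, the Kudla–Rapoport divisor $\mathcal Z(\xi)\to S$ classifies $x\in\operatorname{Hom}_{O_F}(A_0,A)$ with $Q(x)=\xi$. For other $\xi$ put $\mathcal Z(\xi)=0$.

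At $z\in S(\mathbb C)$, the Hodge structure determines a negative plane in $L_z\otimes\mathbb R$, lying over one real place $j=j(z)$. Let $x_z$ be the projection of $x$ to this plane, and put $R(x,z)=-Q(x_z)_j\geq 0$. Let $\bar x\in\mathcal T_z$ be the image of $x$. Define a metrized line bundle $\widehat{\mathcal T}_v$ and Kudla's Green function by
$$\|\bar x\|_v^2=4\pi e^{\gamma_0}v_jR(x,z),\qquad G(\xi,v)(z)=\sum_{0\ne x\in L_z,\ Q(x)=\xi}\beta_1(4\pi v_jR(x,z)).$$
Here $\gamma_0$ is Euler's constant and $\beta_1(r)=\int_1^\infty e^{-rt}\,dt/t$.

Put $\widehat{\mathcal Z}(\xi,v)=(\mathcal Z(\xi),G(\xi,v))$, with $\widehat{\mathcal T}_v$ added when $\xi=0$. These classes lie in $\widehat{\rm Pic}_{\mathbb C}(S)$, the space of arithmetic Cartier divisors with complex coefficients modulo the span of the principal ones.

We call their generating series *modular* if there are finitely many classes $\widehat D_i$ and smooth functions $u_\xi(v,\cdot)$ such that
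$$\widehat{\mathcal Z}(\xi,v)=\sum_i a_i(\xi)\widehat D_i+(0,u_\xi(v,\cdot)).\tag{1.1}$$
Each $\sum a_i(\xi)q^\xi$ must be a holomorphic modular form. For every $z$, the series $\sum u_\xi(v,z)q^\xi$ must converge absolutely and obey the same transformation law. This is the decomposition used in [ES, HSY], with convergence required pointwise in $z$.

### 1.3. Results

**Theorem A.** *For every CM field $F$, every $n\ge 2$ and every $S$ as above, the series $\sum_{\xi\in F_0}\widehat{\mathcal Z}(\xi,v)q^\xi$ is modular of parallel weight $n$, level $\Gamma_0(\mathfrak n)$ and character $\chi$.*

For $F_0=\mathbb Q$, let $\widehat{\mathcal Z}_B(m)$ be the classes formed with Bruinier's Green functions (§2.2). Let $S^*\supset S$ be any normal flat model of the toroidal compactification whose boundary has no vertical component. By [BHY, §4], which allows even discriminants, the classes extend to $\widehat{\mathcal Z}^{\rm tot}_B(m)\in\widehat{\rm CH}^1_{\mathbb C}(S^*)$, with log-log singularities along the boundary.

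**Theorem B.** *For every imaginary quadratic field and every even lattice $L$,*
$$\sum_{m\ge0}\widehat{\mathcal Z}^{\rm tot}_B(m)q^m\in M_n(\Gamma_0(\mathfrak n),\chi)\otimes\widehat{\rm CH}^1_{\mathbb C}(S^*).$$

Odd discriminant and self-dual $L$ is the case treated in [BHKRY, HSY]. The new cases include wild ramification, non-parahoric lattices, and arbitrary $F_0$. The divisors are the moduli-theoretic ones, with all their vertical components. Divisors weighted by cosets of $L$, and cycles of higher codimension, are not treated here.

Both theorems follow from a statement about the series $H_L$ of heights at a single point, given by (2.1) below.

**Theorem C.** *For every pair of rank $n\ge1$ over the ring of integers of a number field, $H_L$ is a real analytic Hilbert modular form of weight $n$, level $\Gamma_0(\mathfrak n)$ and character $\chi$, of moderate growth. Moreover*
$$H_L(-1/\tau)=-\operatorname{Nm}(\tau/i)^n\,[L^\vee:L]^{-1/2}\,H^-_{L^\vee}(\tau),\tag{1.2}$$
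*where $H^-_{L^\vee}$ differs from $H_{L^\vee}$ by an explicit finite sum of classical theta series (§4).*

The proof has two new ingredients. The first is a Fourier duality for deformation lengths, proved with Breuil–Kisin modules (§3). It lets us pass from unimodular quadratic lattices to arbitrary lattices. The second is that Hilbert modularity can be detected on the twisted diagonals $\tau\mapsto\alpha\tau$, where Borcherds products over $\mathbb Q$ are available (§5).

Several ideas are borrowed. The embedding trick is due to Borcherds, and averaging it over a genus appears in [HSY]. Trace forms and GSpin varieties are used in [AGHM]. Improper intersections are handled as in [BHY]. Separating the generic fibre from the vertical classes follows [KRY, Qiu].

## 2. Heights, and the orthogonal input

### 2.1. The height series

Fix a pair over $O_K$, where $K$ is a number field over which all homomorphisms $A_0\to A$ are defined. Fix $0\neq t\in\mathcal T\otimes K$.

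For a homomorphism $x$ over $\overline{\mathbb F}_{\mathfrak p}$, let $\nu_{\mathfrak p}(x)$ be the largest $a$ such that $x$ lifts modulo $\mathfrak p^a$. If $x$ lifts to characteristic zero, put $\nu_{\mathfrak p}(x)=\operatorname{ord}_{\mathfrak p}t$ instead. For $\sigma:K\to\mathbb C$ and $x\in L_\sigma$, put $g_\sigma(x,v)=\beta_1(4\pi v_jR(x))$ if $R(x)>0$, and $g_\sigma(x,v)=-\log\|t\|^2_{\sigma,v}$ if $R(x)=0$. Define
$$[K:\mathbb Q]\,H_L(\tau)=\sum_{\mathfrak p}\log \operatorname{Nm}\mathfrak p\sum_{x\in \operatorname{Hom}_{O_F}(A_0,A)_{\overline{\mathbb F}_{\mathfrak p}}}\nu_{\mathfrak p}(x)q^{Q(x)}+\frac12\sum_\sigma\sum_{x\in L_\sigma}g_\sigma(x,v)q^{Q(x)}.\tag{2.1}$$
By the product formula this is independent of $t$. For $z\in S(O_K)$ write $\operatorname{ht}_z=\widehat{\deg}\,z^*/[K:\mathbb Q]$.

**Lemma 2.1.** *Each $\mathcal Z(\xi)$ defines a Cartier divisor, and $\sum_\xi\operatorname{ht}_z(\widehat{\mathcal Z}(\xi,v))q^\xi=H_L(\tau)$.*

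*Proof.* Étale locally at a geometric point, $\mathcal Z(\xi)$ is a disjoint union of closed subschemes $\mathcal Z(x)$. Let $I$ be the ideal of one of them. By Grothendieck–Messing theory, $x$ induces an $O_F$-linear map on $H_1^{\rm dR}$ modulo $I^2$. The entries of the resulting map $\operatorname{Fil}A_0\to\operatorname{Lie}A$ generate $I/I^2$.

Since $H_1^{\rm dR}(A_0)$ is projective over $O_F\otimes\mathcal O_S$, the map on $H_1^{\rm dR}$ lifts locally to an $O_F$-linear map over $S$. So the obstruction is a section of $\mathcal T$ modulo $I^2$. Hence $I$ is principal, and it is nonzero because $n\geq2$. The obstruction gives a canonical isomorphism $\mathcal O(\mathcal Z(x))\cong\mathcal T$ on $\mathcal Z(x)$.

Now form a rational section of $z^*\mathcal O(\mathcal Z(\xi))$. Use $t$ for each branch containing $z$, and the canonical section for every other branch. Its order at $\mathfrak p$ is $\sum\nu_{\mathfrak p}(x)$. Over $\mathbb C$ the obstruction is the first-order germ of $\bar x$, and $\beta_1(4\pi v_jR)=-\log\|\bar x\|_v^2+o(1)$ as $R\to0$. This gives the archimedean terms. ∎

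### 2.2. Known results over $\mathbb Q$

Take an even $\mathbb Z$-lattice of signature $(2k-2,2)$ with $k\ge2$. Let $\mathcal S$ be its GSpin Shimura variety over $\mathbb Q$ or, if the lattice is unimodular, the integral model over $\mathbb Z$. It carries special divisors and a line bundle $\mathcal T=\boldsymbol\omega^{-1}$ [HM]. Define $\widehat{\mathcal Z}(m,v)$ by the formulas of §1.2. For $v=1$ the metric is that of [HM]. Lemma 2.1 holds on the integral model with the same proof, using special endomorphisms of the Kuga–Satake abelian scheme [HM, §6].

Let $F_{m,\mu}$ be the harmonic Maass forms of weight $2-k$ from [ES, Lemma 2.4]. For $k=2$ normalize them as in [HSY, §7.3], so that they vanish for $m<0$. Let $\widehat{\mathcal Z}_B(m)$ be $\mathcal Z(m)$ equipped with the regularized theta lift of $F_{m,0}$, with $\widehat{\mathcal T}_1$ added when $m=0$. The same definition applies on $S$ when $F_0=\mathbb Q$. We use two known facts.

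**(ES)** One has $\widehat{\mathcal Z}(m,v)-\widehat{\mathcal Z}_B(m)=(0,u_m(v,\cdot))$. For every $z$, the series $\sum u_m(v,z)q^m$ is the zero component of a smooth modular form of weight $k$ for the Weil representation [ES, Theorem 1.3]. All components are $O(\log v)$ as $v\to\infty$, so the series has moderate growth.

**(HM)** The series $\sum\widehat{\mathcal Z}_B(m)q^m$ is the zero component of a holomorphic form of the same type with values in $\widehat{\rm Pic}_{\mathbb C}(\mathcal S)$. Indeed, a weakly holomorphic form is the combination of the $F_{m,\mu}$ dictated by its coefficients of index $\le0$. So the Borcherds products of [HM, Theorem A] give the relations required by the modularity criterion of [Bo, Mc].

## 3. A local Fourier duality

In this section $p$ is any prime, $k=\overline{\mathbb F}_p$, $W=W(k)$, and $K$ is a finite extension of $W[1/p]$. Fix a uniformizer $\pi$ with Eisenstein polynomial $P(u)$, and put $\mathfrak S=W[[u]]$.

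Kisin's functor $L\mapsto M=M(L)$ [Ki, Theorem 1.2.1] is a fully faithful tensor functor, compatible with duals. It sends a Galois-stable lattice in a crystalline representation $V$ to a finite free $\mathfrak S$-module with a Frobenius $\varphi:M\to M[1/P]$. Let $M'$ be the span of $\varphi(M)$. Then:

- $M'[1/P]=M[1/P]$ and $(M/uM)[1/p]=D_{\rm cris}(V)$;
- $(M'/PM')[1/p]=D_{\rm dR}(V)$, with $\operatorname{Fil}^i$ induced by $M'\cap P^iM$;
- the $p$-adic completion of $M[1/u]$ is the étale $\varphi$-module of $L$, which is exact in $L$.

Put $\mathbb V=D_{\rm cris}(V)^{\varphi=1}$. Each $x\in\mathbb V$ has a unique $\varphi$-invariant lift $\tilde x\in M\otimes W[1/p][[u]]$. Define
$$a_L(x)=\sup\{a\ge0:\ \tilde x\bmod u^a\in M/u^aM\},\qquad \mathbb L(L)=\{x:a_L(x)\ge1\}.$$
By full faithfulness, $a_L(x)=\infty$ exactly when $x$ comes from a Galois-invariant vector of $L$.

From now on assume that $\operatorname{gr}^iD_{\rm dR}(V)$ has dimension $1$ for $i=\pm1$ and vanishes for $|i|>1$. Let $N$ be the reflexive hull of $M+M'$. Both $N$ and $M\cap M'$ are free. Each of $N/M$, $N/M'$ and $M'/(M\cap M')$ has projective dimension one and is supported on $P=0$ with generic length one. So each is free of rank one over $O_K$. In particular, $N/M$ is a lattice in $D_{\rm dR}/\operatorname{Fil}^0$.

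Let $\varepsilon=\varepsilon(L)$ be the length of $N/(M+M')$. It is also the colength of $M'/(M\cap M')$ in $N/M$, and
$$M+M'=M+u^\varepsilon N=M'+u^\varepsilon N.\tag{3.1}$$
Write $L^\vee=\operatorname{Hom}(L,\mathbb Z_p)$. Dualizing $0\to M\cap M'\to M\oplus M'\to M+M'\to0$ shows that $N(L^\vee)=(M\cap M')^\vee$. It also shows that $\varepsilon(L^\vee)$ is the length of $\operatorname{Ext}^2(N/(M+M'),\mathfrak S)$. Hence $\varepsilon(L^\vee)=\varepsilon(L)$.

If $\varepsilon>0$, then (3.1) shows that $\varphi$ is bijective on $M/uM$. Therefore
$$\varepsilon(L)>0\ \Longrightarrow\ M/uM=\mathbb L(L)\otimes W\ \text{ and }\ \mathbb L(L^\vee)=\mathbb L(L)^\vee.\tag{3.2}$$

Fix $0\ne t\in D_{\rm dR}/\operatorname{Fil}^0$, and likewise for the dual representation. Define three functions on $\mathbb V$:
$$\nu_L(x)=\begin{cases}a_L(x)&\text{if }a_L(x)<\infty,\\ \operatorname{ord}_{N/M}(t)&\text{otherwise,}\end{cases}\qquad e_L=\varepsilon(L)\mathbf 1_{\mathbb L(L)},\qquad\nu_L^-=\nu_L-e_L .$$
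If $\Lambda$ has trivial Galois action, then $\nu_{L\oplus\Lambda}=\nu_L\otimes\mathbf 1_\Lambda$ and $e_{L\oplus\Lambda}=e_L\otimes\mathbf 1_\Lambda$.

**Lemma 3.1.** *Let $L=\operatorname{Hom}_{O_F}(T_pA_0,T_pA)$ for a pair over $O_K$. Then $a_L(x)$ is the largest $a$ such that $x$ is a homomorphism of $p$-divisible groups over $O_K/\pi^a$. Moreover $N/M=\mathcal T$, and $\varepsilon(L)$ is the length of the cokernel of $\operatorname{Hom}_{O_F}(H_1^{\rm dR}A_0,H_1^{\rm dR}A)\to\mathcal T$.*

*Proof.* Let $\mathfrak M_0$ and $\mathfrak M$ be the modules of $T_pA_0$ and $T_pA$. We use Lau's classification, valid for all $p$, as stated in [KM, Theorem 2.12]. Homomorphisms over $O_K/\pi^a$ are the $\varphi$-equivariant maps $\mathfrak M_0/u^a\to\mathfrak M/u^a$. Also $\mathfrak M'/P\mathfrak M'=H_1^{\rm dR}(A)$ and $\mathfrak M'/\mathfrak M=\operatorname{Lie}A$.

The module $\mathfrak M_0$ has depth two over the regular ring $O_F\otimes\mathfrak S$, so it is projective. We have $M=\operatorname{Hom}_{O_F\otimes\mathfrak S}(\mathfrak M_0,\mathfrak M)$, since both sides are reflexive and agree in codimension one. The first assertion follows.

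The module $\{f\in\operatorname{Hom}_{O_F\otimes\mathfrak S}(\mathfrak M_0,\mathfrak M'):f(P\mathfrak M_0')\subset\mathfrak M\}$ is reflexive and contains $M+M'$. By projectivity, its quotient by $M$ is $\mathcal T$, which has rank one. So this module is $N$. The map $M'\to N/M$ is then the stated map on de Rham homology. ∎

The next lemma is the key computation.

**Lemma 3.2.** *Let $f:L_1\to\mathbb Z_p$ be a surjective Galois-invariant functional and let $L=f^{-1}(p\mathbb Z_p)$, so that $L^\vee=L_1^\vee+\mathbb Z_pf/p$. There is $\kappa\in\{0,1\}$ such that*

(a) *$\nu_{L_1}(x)=\nu_L(x)+\kappa e_{L_1}(x)$ for all $x\in\mathbb V$ with $f(x)=0$;*

(b) *$\nu^-_{L^\vee}(y)=\sum_{j=0}^{p-1}(\nu^-_{L_1^\vee}+\kappa e_{L_1^\vee})(y+jf/p)$ for all $y\in\mathbb V^\vee$.*

*Proof.* A subscript $1$ refers to $L_1$.

*Step 1.* Consider first any inclusion $L\subset L_1$ of index $p$ with trivial Galois action on the quotient. A generator of $L_1/L$ identifies $(M_1/M)[1/u]$ with $k((u))$, with $\varphi(z)=z^p$. The following quotients have no $u$-torsion, so for some integers $b$ and $g$,
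$$M_1/M=u^bk[[u]],\qquad M_1'/M'=u^{pb}k[[u]],\qquad N_1/N=u^gk[[u]],\qquad g\le\min(b,pb).$$
Thus $N/M$ has colength $b-g$ in $N_1/M_1$, and $N/M'$ has colength $pb-g$ in $N_1/M_1'$.

Suppose $a=a_{L_1}(x)>0$. Take $m\in M_1$ congruent to $\tilde x$ modulo $u^a$, and let $z$ be its image in $M_1/M$. By definition,
$$a_L(x)=\min(a,\operatorname{ord}z-b).\tag{3.3}$$
If $a<\infty$, we can choose $m$ so that
$$\sum_{j\in\mathbb F_p}\operatorname{ord}(z+j)=\operatorname{ord}(z-z^p)=a+g.\tag{3.4}$$
To see this, write $m-\varphi(m)=u^aw$ with $w\in N_1$. If $w\equiv m_0 \bmod uN_1$ for some $m_0\in M_1$, then $m-u^am_0$ is $\varphi$-invariant modulo $u^{a+1}$. This contradicts the maximality of $a$, so $w$ generates $N_1/M_1$. If $b>g$, the image of $w$ in $N_1/N$ therefore has order $g$, which gives (3.4). If $b=g$, we obtain (3.4) by adding to $m$ a suitable element of $u^aM_1$.

*Step 2: proof of (a).* Use the generator on which $f$ equals $1$. Then $f$ induces the inclusion $N_1/N\subset k[[u]]$, so $b\ge g\ge0$. Put $\kappa=1$ if $b>0$, and $\kappa=0$ if $b=0$.

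Reducing (3.1) for $L_1$ modulo $N$ gives $b=\min(pb,g+\varepsilon_1)$. Hence in both cases
$$b-g=\kappa\varepsilon_1.$$
This proves (a) when $a=\infty$. The case $a=0$ is trivial. Suppose $0<a<\infty$. If $b>0$, then (3.4) gives $\operatorname{ord}z=a+g$, so $a_L(x)=a-\varepsilon_1$. If $b=0$, then $f(x)=0$ gives $\operatorname{ord}z\ge a$, so $a_L(x)=a$.

*Step 3: proof of (b).* Apply Step 1 to $L_1^\vee\subset L^\vee$ with generator $f/p$, and call the invariants $b^\vee$ and $g^\vee$. Since $M^\vee/M_1^\vee=\operatorname{Hom}(M_1/M,k[[u]])$, we have $b^\vee=-b$.

Put $\delta=pb^\vee-g^\vee\ge0$. The module $N(L^\vee)/M(L^\vee)'$ is $O_K$-dual to $M'/(M\cap M')$. So $\delta$ is the colength of $M'/(M\cap M')$ in $M_1'/(M_1\cap M_1')$, that is,
$$\delta=(b-g)+\varepsilon-\varepsilon_1=\varepsilon-(1-\kappa)\varepsilon_1 .$$
We claim that
$$\nu_{L^\vee}(y)=\sum_j\nu_{L_1^\vee}(y+jf/p)+\delta\,\mathbf 1_{\mathbb L(L^\vee)}(y).\tag{3.5}$$
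Let $a=a_{L^\vee}(y)$. If $a=0$, both sides vanish.

If $0<a<\infty$, the numbers $\operatorname{ord}(z+j)+b$ are nonnegative, and by (3.4) their sum is $a-\delta$. So each is at most $a$. By (3.3) they are the numbers $a_{L_1^\vee}(y+jf/p)$, which gives (3.5).

If $a=\infty$, we may translate $y$ into $L_1^\vee$. The $p-1$ terms with $j\ne0$ then equal $b$, while $\nu_{L^\vee}(y)-\nu_{L_1^\vee}(y)=b^\vee-g^\vee=\delta+(p-1)b$. This proves (3.5).

If $\kappa=1$ or $\varepsilon_1=0$, then (3.5) is (b). Otherwise $b=0$ and $\varepsilon\ge\varepsilon_1>0$. By (3.2), $\mathbb L(L_1^\vee)$ has index $p$ in $\mathbb L(L^\vee)$. It does not contain $f/p$, because $a_{L_1^\vee}(f/p)=b=0$. Thus $\sum_je_{L_1^\vee}(y+jf/p)=\varepsilon_1\mathbf 1_{\mathbb L(L^\vee)}(y)$, and (b) again follows from (3.5). ∎

**Proposition 3.3.** *Let $U$ be a trivial representation and $L^\diamond\subset V\oplus U$ a stable lattice. Put $L=L^\diamond\cap V$, and define functions on $\mathbb V$ and $\mathbb V^\vee$ by*
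$$D(x)=\nu_{L^\diamond}(x)-\nu_L(x),\qquad D^*(y)=\nu^-_{L^\vee}(y)-\sum_{\mu\in U^\vee/(U^\vee\cap L^{\diamond\vee})}\nu^-_{L^{\diamond\vee}}(y+\mu).$$
*Either both functions vanish, or all slopes of $D_{\rm cris}(V)$ are zero. In the second case $D$ is a Schwartz function with Fourier transform $D^*$. The measure gives a lattice $\mathbb L\subset\mathbb V$ volume $p^s$, where $s$ is the relative length of $\mathbb L\otimes W$ over $M(L)/uM(L)$.*

*Proof.* Choose a chain $L^\diamond\cap U=\Lambda_0\subset\dots\subset\Lambda_r=\operatorname{pr}_U(L^\diamond)$ with steps of index $p$. Put $L_i=L^\diamond\cap(V\oplus\Lambda_i)$. Then $L_0=L\oplus\Lambda_0$, $L_r=L^\diamond$ and $L_i^\vee\cap U^\vee=\Lambda_i^\vee$.

Lemma 3.2 applies to each step, with $f$ a functional on $U$. Sum (a) over $i$, and sum (b) over $U^\vee/\Lambda_{i-1}^\vee$ and then over $i$. This gives
$$D(x)=\sum_{i=1}^r\kappa_ie_{L_i}(x),\qquad D^*(y)=\sum_{i=1}^r\kappa_i\sum_{\mu\in U^\vee/\Lambda_i^\vee}e_{L_i^\vee}(y+\mu).$$

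Suppose $\varepsilon(L_i)>0$. By (3.2) all slopes are zero. Give $\Lambda_i$ volume one. Since $M(L_0)/u$ has colength $i$ in $M(L_i)/u$, the lattice $\mathbb L(L_i)\subset\mathbb V\oplus U$ has volume one. By (3.2), the Fourier transform of $e_{L_i}$ is therefore $e_{L_i^\vee}$. Finally, Fourier transform turns restriction to $\mathbb V$ into integration over $U^\vee$, where $\Lambda_i^\vee$ has volume one. ∎

If $V$ has a nondegenerate invariant quadratic form, the self-dual measure on $\mathbb V$ is $[L^\vee:L]^{-1/2}$ times the measure above.

## 4. Height series of general lattices

Return to a pair over $O_K$, with $K$ a number field that we enlarge when necessary. From now on rational multiples of polarizations are allowed. Let $V$ denote $\operatorname{Hom}_F(H_1A_0,H_1A)$ in its various realizations. We add a space $U$ with trivial Hodge structure and trivial Galois action, in one of two ways.

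**(I)** Fix a totally positive $\alpha\in F_0$, and give $V$ the $\mathbb Q$-valued form $\operatorname{Tr}(\alpha Q)$. Let $U$ be a positive definite quadratic space over $\mathbb Q$, and let $\tau\in\mathbb H$.

**(II)** Let $U$ be a totally positive definite hermitian space over $F$, and let $\tau\in\mathbb H^d$.

In both cases write $Q$ for the form on $V\oplus U$. A *lattice* $L=L_p\times L^p$ is a Galois-stable compact open subgroup of the finite adelic realization of $V\oplus U$. It determines Betti lattices $L_\sigma$.

For $\mathfrak p\mid p$ put $V_{\mathfrak p}=\operatorname{Hom}_{O_F}(A_0,A)_{\overline{\mathbb F}_{\mathfrak p}}\otimes\mathbb Q$. Apply §3 over the completed maximal unramified extension of $K_{\mathfrak p}$. For a function $\psi$ on $\mathbb V\oplus U_p$, put
$$\theta_{\mathfrak p}(\psi;L)=\frac{\log\operatorname{Nm}\mathfrak p}{[K:\mathbb Q]}\sum_{x\in V_{\mathfrak p}\oplus U}\mathbf 1_{L^p}(x)\psi(x)q^{Q(x)}.$$
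Define
$$H_L=\sum_{\mathfrak p}\theta_{\mathfrak p}(\nu_{L_p};L)+\frac1{2[K:\mathbb Q]}\sum_\sigma\sum_{x\in L_\sigma}g_\sigma(x,v)q^{Q(x)},\qquad H^-_L=H_L-\sum_{\mathfrak p}\theta_{\mathfrak p}(e_{L_p};L).\tag{4.1}$$

In case (II), an $O_F$-lattice belongs to a pair $(A_0,A')$ with $A'$ isogenous to $A\times A_0^{\dim U}$. By Lemma 3.1 and Serre–Tate theory, $H_L$ is then the series (2.1). Lemma 3.1 also shows that $H_L^-$ is independent of $K$, and that $e_{L_p}=0$ for almost all $\mathfrak p$. For $L\subset V$, the series of case (I) is $H_L(\alpha\tau)$.

Call the terms involving $t$ *regularized*. They come from the Hodge classes in $L$, and their sum is a positive definite theta series times an affine function of the $\log v_j$. All other terms have nonnegative coefficients.

**Lemma 4.1.** *If such a series converges absolutely at $(iy,\dots,iy)$ for all $y>0$, then it converges absolutely everywhere and is real analytic.*

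*Proof.* Replace $v_j$ by $w=(\tau_j-\tau'_j)/2i$, with $\operatorname{Im}\tau_j'<0$. For $\operatorname{Re}w\ge y$ we have
$$|\beta_1(4\pi wR)|\le e^{-4\pi(\operatorname{Re}w-y)R}\beta_1(4\pi yR).$$
Also $Q(x)_j\ge-R(x)$ at the indefinite place. So if $y\le\min_k(\operatorname{Im}\tau_k,-\operatorname{Im}\tau'_k)$, each non-regularized term is bounded by its value at $(iy,\dots,iy)$. The series is therefore holomorphic in $(\tau,\tau')$. ∎

**Proposition 4.2.** *In case (I), let $\dim U\ge2d+3$, and let $L^\diamond\subset V\oplus U$ be even unimodular of rank $2k$. For $K$ large:*

1. *$\varepsilon(L^\diamond_p)=0$ at every $\mathfrak p$, and enlarging $K$ multiplies $\nu_{L_p^\diamond}$ by the ramification index;*
2. *$H_{L^\diamond}$ converges absolutely and is modular of weight $k$ for $\mathrm{SL}_2(\mathbb Z)$.*

*Proof.* The Hodge structure on $V^\diamond=V\oplus U$ defines a point $z^\diamond$ of the GSpin variety $\mathcal S$ of $L^\diamond$, with Kuga–Satake variety $B$. We show that $H_{L^\diamond}$ is the height series of $z^\diamond$.

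*Realizations.* By Hasse–Minkowski, $U=F\oplus U'$, where $F$ carries the form $\operatorname{Tr}_{F_0/\mathbb Q}(\alpha x\bar x)$. Then $V^+=V\oplus F$ belongs to the pair $(A_0,A\times A_0)$. The group $\mathrm{SU}(V^+)$ is simply connected, so it lifts to $\mathrm{Spin}(V^\diamond)$.

Let $Y$ be a ball quotient for a small congruence subgroup of $\mathrm{SU}(V^+)$. It is defined over a number field, carries a family of pairs $(A_0,A^+)$, and maps to $\mathcal S$. Our data give an algebraic point $z\in Y$ above $z^\diamond$.

The embedding $V^+\oplus U'\to\operatorname{End}H_1(B)$ is a family of Hodge cycles on $A_0\times A^+\times B$. By Deligne [De], it has étale and horizontal de Rham realizations over a number field, compatible with every complex embedding. By Blasius [Bl], at $z$ they are compatible with the $p$-adic comparison isomorphisms.

For $\ell\ne p$, inertia at $\mathfrak p$ acts trivially on $V^\diamond_\ell$, so it acts by scalars on $T_\ell B$. Thus $B$ has potentially good reduction. Since $\mathcal S$ is obtained by normalizing a Siegel moduli stack, $z^\diamond\in\mathcal S(O_K)$ for $K$ large.

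*Special endomorphisms.* We claim that these realizations identify $V_{\mathfrak p}\oplus U$ with the special quasi-endomorphisms of $B_{\overline{\mathbb F}_{\mathfrak p}}$.

Let $x_0=(0,1)\in V^+$. Take a small $\mathfrak p$-adic closed disc $\Delta\subset Y$ centred at $z$, transverse to the divisor along which $x_0$ remains a Hodge class. If $\Delta$ is small enough, the abelian schemes extend over its integral model and are constant modulo $p$. Their prime-to-$p$ Tate modules are then constant. Their de Rham homology, with its connection, is trivialized by the crystalline homology of the special fibre [BO].

A horizontal section $y$ of $V^\diamond_{\rm dR}$ has an image $s_y$ in the line bundle $V^\diamond_{\rm dR}/\operatorname{Fil}^0$. This is an analytic function on $\Delta$, linear in $y$, and $s_{x_0}$ has a simple zero at $z$. So for any horizontal $x$ and $r\gg0$, the section $y=x_0+p^rx$ lies in $\operatorname{Fil}^0$ at some point $z'\in\Delta$.

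If $x\in V_{\mathfrak p}$, then $y$ lifts to a quasi-homomorphism $A_0\to A^+_{z'}$ [BO, Theorem 3.15]. It is thus a Hodge class in $V^\diamond$ at $z'$, and so a special quasi-endomorphism of $B_{z'}$. Reducing and subtracting $x_0$ shows that $x$ is a special quasi-endomorphism of $B_{\overline{\mathbb F}_{\mathfrak p}}$.

Conversely, let $x$ be a special quasi-endomorphism orthogonal to $U$. Then $y$ lifts to $B_{z'}$ and gives a Hodge class orthogonal to $U'$. This is a quasi-homomorphism $A_0\to A^+_{z'}$, so $x\in V_{\mathfrak p}$. This proves the claim.

*Lengths.* Put $M=M(L_p^\diamond)$ and $\mathfrak M=M(T_pB)$. The map $M\to\operatorname{End}\mathfrak M$ satisfies the Clifford relation $xy+yx=[x,y]$ for a perfect bilinear form. It is therefore injective modulo the maximal ideal, so $M$ is a direct summand. The same holds for $M'$ in $\operatorname{End}\mathfrak M'$.

By Lau's classification, $a_{L^\diamond_p}(x)$ is the length of the deformation locus of $x$ on $B[p^\infty]$. Moreover $M'/PM'$ is the integral bundle $V^\diamond_{\rm dR}\subset\operatorname{End}H_1^{\rm dR}(B)$. Hence $M'/(M\cap M')=\boldsymbol\omega^{-1}$.

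As in Lemma 3.1, the map $\boldsymbol\omega^{-1}\to\operatorname{Hom}(\operatorname{Fil}B,\operatorname{Lie}B)$ factors through $N/M$. Let $w$ generate $\operatorname{Fil}^1V^\diamond_{\rm dR}$, and choose $y$ with $[w,y]=1$. Since $w$ kills $\operatorname{Fil}B$, we have $wyh=h$ for $h\in\operatorname{Fil}B$. So the image of $y$ in $\operatorname{Hom}(\operatorname{Fil}B,\operatorname{Lie}B)$ is nonzero modulo $\pi$. Therefore $N/M=\boldsymbol\omega^{-1}$ and $\varepsilon=0$. This proves (1).

By the orthogonal form of Lemma 2.1, $H_{L^\diamond}$ is the height series of $z^\diamond$. By (ES) and (HM) it is the Fourier series of a smooth modular form, so it converges absolutely as a Fourier series. Its non-regularized terms are nonnegative, so it also converges absolutely term by term. ∎

**Corollary 4.3.** *For an $O_F$-lattice $L\subset V$, the series $H_L$ and $H_L^-$ converge absolutely on $\mathbb H^d$, are real analytic, and have moderate growth. If $\alpha$ is totally positive and $\operatorname{Tr}(\alpha Q)$ is integral on $L$, then $\operatorname{Tr}(\alpha\xi)\in\mathbb Z$ for every exponent $\xi$ occurring in them.*

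*Proof.* By [Ni, §1.10], there is a positive definite even lattice $\Lambda$, of arbitrarily large rank, whose discriminant form is opposite to that of $(L,\operatorname{Tr}\alpha Q)$. Gluing gives an even unimodular lattice $L^\diamond\supset L\oplus\Lambda$ in which both summands are primitive.

Since $a_{L_p}\le a_{L_p^\diamond}$, the non-regularized terms of $H_L(\alpha\tau)$ are dominated by terms of $H_{L^\diamond}$. Lemma 4.1, applied with rational $\alpha$, gives convergence and analyticity. The non-regularized part of $H_{L^\diamond}(iy)$ decreases with $y$, and by modularity it is $O(y^{-C})$ as $y\to0$. This gives moderate growth. The last assertion holds because special endomorphisms have integral norm. ∎

## 5. Proof of Theorem C

Let $L\subset V$ be even. In case (I) or (II), take a lattice $L^\diamond$ with $L^\diamond\cap V=L$ and with $\Lambda=L^\diamond\cap U$ even. Put $\mathcal A=\operatorname{pr}_U(L^\diamond)/\Lambda$. In both applications below, $L^\diamond$ is even, so $\mathcal A\subset\Lambda^\vee/\Lambda$.

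For $\mu\in\mathcal A$, define $H_\mu$ as in (4.1), with $x$ running over $V_{\mathfrak p}$ or $V_\sigma$. At a finite place use the weight $\mathbf 1_{L^{\diamond p}}(x+\mu)\nu_{L_p^\diamond}(x+\mu)$. At an infinite place impose the condition $x+\mu\in L^\diamond$.

Fix another nonzero positive definite even lattice $\Lambda_1$ of the same kind. For $r\ge0$, let $h$ be a finite adelic isometry of $(\Lambda\oplus\Lambda_1^r)\otimes\mathbb Q$, unitary in case (II). Let $\theta_\mu(\tau,h)$ be the theta series of the coset $h(\mu+\Lambda\oplus\Lambda_1^r)$. Since $h$ induces isomorphisms of Galois lattices,
$$H_{h(L^\diamond\oplus\Lambda_1^r)}=\sum_{\mu\in\mathcal A}H_\mu\,\theta_\mu(\cdot,h).\tag{5.1}$$
In both applications, Proposition 4.2(1) or Lemma 3.1 shows that $H_\mu$ does not change when $K$ is enlarged. By (5.1) with $r=0$ and Lemma 4.1, it is real analytic.

**Lemma 5.1.** *If real analytic functions $G_\mu$ satisfy $\sum_\mu G_\mu\theta_\mu(\cdot,h)=0$ for all $r$ and $h$, then $G_0=0$.*

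*Proof.* In case (I), read $F_0=\mathbb Q$. By the Siegel–Weil formula [We], for large $r$ the average of $\theta_\mu$ over $h$ is an Eisenstein series
$$\delta_{\mu,0}+\sum_{(c_1:c_2)\in\mathbb P^1(F_0),\ c_1\ne0}\epsilon_{\mu,r}(c_1,c_2)\left(\frac{\operatorname{Nm}(c_1O+c_2O)}{\operatorname{Nm}(c_1\tau+c_2)}\right)^{w_r},$$
of weight $w_r\to\infty$. Here $|\epsilon_{\mu,r}|\le1$, because the Weil representation is unitary.

Each ratio has absolute value at most $1/\operatorname{Nm}v$. So for $\operatorname{Nm}v>1$, the average tends to $\delta_{\mu,0}$ by dominated convergence. Hence $G_0$ vanishes on an open set, and therefore everywhere. ∎

**Step 1: inversion on twisted diagonals.** Work in case (I), with $\alpha\in O$ totally positive. In this step duals are taken for $\operatorname{Tr}(\alpha Q)$. Choose $L^\diamond$ unimodular as in Corollary 4.3, and take $\Lambda_1=E_8$.

An even unimodular lattice of signature $(2k-2,2)$ has $k\equiv2\pmod4$. So by Proposition 4.2, the left side of (5.1) satisfies $H(-1/\tau)=-(\tau/i)^kH(\tau)$. Insert the inversion formula for the $\theta_\mu$ and apply Lemma 5.1. This gives
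$$|\mathcal A|^{-1/2}\sum_\mu H_\mu(-1/\tau)=-(\tau/i)^{nd}H_0(\tau).$$
With $c(\tau)=(\tau/i)^{nd}[L^\vee:L]^{-1/2}$, this is equivalent to
$$H_0(-1/\tau)=-c(\tau)\sum_\mu H_\mu(\tau).\tag{5.2}$$

Let $D_{\mathfrak p}$ and $D^*_{\mathfrak p}$ be as in Proposition 3.3. They vanish unless $p$ divides $|\mathcal A|$. Since $L^{\diamond\vee}=L^\diamond$ and $\varepsilon(L_p^\diamond)=0$, the definitions give
$$H_0=H_L+\sum_{\mathfrak p}\theta_{\mathfrak p}(D_{\mathfrak p};L),\qquad\sum_\mu H_\mu=H^-_{L^\vee}-\sum_{\mathfrak p}\theta_{\mathfrak p}(D_{\mathfrak p}^*;L^\vee),\tag{5.3}$$
where the theta series are summed over $V_{\mathfrak p}$.

Suppose all slopes at $\mathfrak p$ are zero. The Frobenius endomorphism of $A_0$ lies in $F$. The quotient of the Frobenius of $A$ by this element has eigenvalues of absolute value one at every place, so it has finite order. By Tate's theorem, $V_{\mathfrak p}$ then has rank $n$ over $F$. It is therefore a rational structure on $\mathbb V$ and on every $V_\ell$ with $\ell\neq p$.

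Poisson summation and Proposition 3.3 now give
$$\theta_{\mathfrak p}(D_{\mathfrak p};L)(-1/\tau)=c(\tau)\,\theta_{\mathfrak p}(D_{\mathfrak p}^*;L^\vee)(\tau).$$
When (5.3) is substituted into (5.2), these terms cancel. What remains is $H_L(-1/\tau)=-c(\tau)H^-_{L^\vee}(\tau)$.

**Step 2: inversion on $\mathbb H^d$.** Return to the original meaning of $L^\vee$. The dual lattice in Step 1 is $\alpha^{-1}L^\vee$, and it contains $L$ with index $\operatorname{Nm}(\alpha)^{2n}[L^\vee:L]$. Its series in case (I) is $H^-_{L^\vee}(\tau/\alpha)$. So Step 1 says exactly that (1.2) holds at every point $\tau/\alpha$ with $\tau\in\mathbb H$. These points include a dense subset of $(i\mathbb R_{>0})^d$.

It remains to see that the difference of the two sides of (1.2) is holomorphic. Termwise differentiation, which also applies to the regularized terms, gives
$$\frac{\partial H_L}{\partial\bar\tau_j}=\frac{-i}{4[K:\mathbb Q]v_j}\sum_{\sigma:\,j(\sigma)=j}\vartheta_{L_\sigma},\qquad\vartheta_{L_\sigma}(\tau)=\sum_{x\in L_\sigma}e^{-4\pi v_jR(x)}q^{Q(x)}.$$
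The same formula holds for $H^-_{L^\vee}$, with $L^\vee$ in place of $L$. By Poisson summation,
$$\vartheta_{L_\sigma}(-1/\tau)=-\frac{\bar\tau_j}{\tau_j}\operatorname{Nm}(\tau/i)^n[L^\vee:L]^{-1/2}\vartheta_{L^\vee_\sigma}(\tau).$$
So the two sides of (1.2) have the same $\bar\tau_j$-derivatives. Their difference is holomorphic and vanishes on $(i\mathbb R_{>0})^d$, hence vanishes identically. This proves (1.2).

**Step 3: unipotent elements.** Totally positive elements generate every fractional ideal additively. So by Corollary 4.3, $H_L$ is invariant under translation by $O$, and $H^-_{L^\vee}$ is invariant under translation by $\mathfrak n$. By (1.2), $H_L$ is invariant in weight $n$ under
$$\begin{pmatrix}1&O\\0&1\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}1&0\\\mathfrak n&1\end{pmatrix}.$$
If $F_0\ne\mathbb Q$, the group generated by these contains $\Gamma(\mathfrak n)$. This is Vaserstein's theorem [Va], which applies because $F_0$ has a real place and infinitely many units.

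**Step 4: the full level.** Let $\Sigma$ be the set of primes dividing $[L^\vee:L]$. If $F_0=\mathbb Q$, use the lattices of Step 1 with $\alpha=1$, and put $m'=1$.

If $F_0\ne\mathbb Q$, use case (II). By weak approximation there is a totally positive even $O_F$-lattice $\Lambda$ with $\Lambda_p\cong(L_p,-Q)$ for $p\in\Sigma$. Put
$$L_p^\diamond=\{(x,y)\in L_p^\vee\oplus L_p^\vee:x-y\in L_p\}\quad(p\in\Sigma),\qquad L^\diamond_p=L_p\oplus\Lambda_p\quad(p\notin\Sigma).$$
This lattice is even, and it is unimodular at $\Sigma$. Choose $\Lambda_1$ of even rank and unimodular at $\Sigma$. Let $m'$ be an integer prime to $\Sigma$ and divisible by the levels of $L^\diamond$ and $\Lambda_1$.

In either case, the left side of (5.1) is invariant under $\Gamma(m')$, by Proposition 4.2 or by Step 3.

Let $m$ be a high power of $\prod_{p\in\Sigma}p$. Let $\gamma\in\Gamma(m')$ be diagonal modulo $m$, with upper left entry $a$. The classical transformation law gives $\theta_\mu|\gamma=\chi(\gamma)\theta_{a\mu}$ for all $r$ and $h$. Since $\chi^2=1$, Lemma 5.1 gives $H_0|\gamma=\chi(\gamma)H_0$.

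The first identity in (5.3) still holds. Each $D_{\mathfrak p}$ is a Schwartz function invariant under $(O\otimes\mathbb Z_p)^\times$, because $L$ and $L^\diamond$ are $O$-modules. So for $m$ large, $\theta_{\mathfrak p}(D_{\mathfrak p};L)$ also transforms by $\chi(\gamma)$. Hence $H_L|\gamma=\chi(\gamma)H_L$.

These elements $\gamma$ include $\Gamma(mm')$. Together with the unipotent elements of Step 3 they generate $\Gamma_0(\mathfrak n)$, as one checks modulo $mm'$. Theorem C is proved. ∎

## 6. Proofs of Theorems A and B

We may replace $S$ by its normalization in a finite étale cover of $X$, since pullback followed by the norm is multiplication by the degree. After adding level structure, we may therefore assume that $S$ is a scheme. Let $E$ be the field of constants of $X$. Then $S$ is an $O_E$-scheme with geometrically connected generic fibre.

Let $\mathcal V\subset\widehat{\rm Pic}_{\mathbb C}(S)$ be spanned by vertical Cartier divisors with locally constant Green functions.

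**Lemma 6.1.** *The space $\mathcal V$ is finite dimensional, and the functionals $\operatorname{ht}_z$, for integral points $z$ over number fields, separate its elements.*

*Proof.* Almost all fibres are irreducible. The classes pulled back from $O_E$ span the line $\mathbb C\cdot(0,1)$, by finiteness of the class number and the unit theorem. So $\dim\mathcal V<\infty$.

CM points of $X$ extend to integral points, so $S\to\operatorname{Spec}O_E$ is surjective. Suppose that $(Y,c)\in\mathcal V$ has all heights zero, with $Y$ supported over a finite set $\Sigma$ of primes. For $\mathfrak p\in\Sigma$, the valuation of a local equation of $Y$ defines a locally constant, Galois-invariant function $i_{\mathfrak p}$ on $S(O_{\overline{E}_{\mathfrak p}})$.

Choose arbitrary points $y_{\mathfrak p}$ in these sets. By Moret-Bailly's theorem [MB, Théorème 1.3], there is an algebraic point, integral outside $\Sigma$, all of whose $\mathfrak p$-adic conjugates are close to Galois conjugates of $y_{\mathfrak p}$. The theorem applies because we impose no condition at infinity.

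This point is integral everywhere. Its height is $\sum_{\mathfrak p}c_{\mathfrak p}i_{\mathfrak p}(y_{\mathfrak p})$ plus a constant, with fixed $c_{\mathfrak p}>0$. So each $i_{\mathfrak p}$ is constant. Since $S$ is flat and normal, $Y$ is a combination of full fibres. Thus $(Y,c)$ is a multiple of $(0,1)$ with height zero, so it vanishes. ∎

We next show that (1.1) holds up to an error $\rho_\xi(v)\in\mathcal V$.

*The case $F_0\ne\mathbb Q$.* Here $X$ is projective. By Liu [Liu, Theorem 3.5], the series of generic classes is a holomorphic modular form with values in $\operatorname{Pic}(X_{\mathbb C})_{\mathbb C}$. Its weight, level and character are those attached to the characteristic function of $L$. Since $\operatorname{Pic}(X)_{\mathbb C}$ injects into this space, there are modular forms $\sum a_i(\xi)q^\xi$ and classes $\widehat D_i$ with
$$\widehat{\mathcal Z}(\xi,v)-\sum_ia_i(\xi)\widehat D_i=(Y_\xi,w_\xi(v,\cdot)),$$
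where $Y_\xi$ is vertical and $w_\xi$ is smooth.

Let $u_\xi$ be $w_\xi$ minus its mean on each component of $S(\mathbb C)$. The curvature forms of the $\widehat{\mathcal Z}(\xi,v)$ are the coefficients of the Kudla–Millson theta series [Ku2, §4]. That series is modular and converges absolutely in the $C^\infty$ topology. The function $u_\xi$ is recovered from $dd^cu_\xi$ by a fixed continuous linear operator, given by Green's operator. So $\sum u_\xi q^\xi$ converges absolutely and is modular. The error $\rho_\xi(v)=(Y_\xi,w_\xi-u_\xi)$ lies in $\mathcal V$.

*The case $F_0=\mathbb Q$.* After passing to a finite cover, $X$ maps to the GSpin variety of $(L,Q)$, as in the proof of Proposition 4.2. The special divisors and Green functions pull back to ours. By (HM), the series $\sum\widehat{\mathcal Z}_B(m)q^m$ is modular after restriction to $X$, and hence modulo $\mathcal V$. Take $u_m$ from (ES). The error $\rho_m$ is then independent of $v$ and vanishes for $m<0$.

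*Conclusion.* Apply $\operatorname{ht}_z$. By Lemma 2.1 and Theorem C, the series $\sum\operatorname{ht}_z(\rho_\xi(v))q^\xi$ converges absolutely and satisfies the transformation law. By Lemma 6.1, finitely many heights give coordinates on $\mathcal V$. So the same holds for $\sum\rho_\xi(v)q^\xi$ itself.

If $F_0\ne\mathbb Q$, write $\mathcal V=\mathcal V_0\oplus\mathbb C\cdot(0,1)$. The $\mathcal V_0$-component of $\rho_\xi(v)$ depends only on $Y_\xi$, so its generating series is holomorphic. By Koecher's principle it is a holomorphic modular form. The other component can be absorbed into $u_\xi$. This proves (1.1).

If $F_0=\mathbb Q$, the series $\sum\rho_mq^m$ is holomorphic. It has moderate growth by Theorem C and (ES), so it is a holomorphic modular form. Hence $\sum\widehat{\mathcal Z}_B(m)q^m$ is a holomorphic modular form with values in $\widehat{\rm Pic}_{\mathbb C}(S)$, and (1.1) follows. Theorem A is proved.

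Finally, restriction $\widehat{\rm CH}^1_{\mathbb C}(S^*)\to\widehat{\rm CH}^1_{\mathbb C}(S)$ is injective. A class in the kernel is represented by a boundary divisor with Green function $0$. The boundary is horizontal, and a logarithmic singularity cannot be cancelled by a log-log term, so that divisor is zero. Every linear relation among the $\widehat{\mathcal Z}_B(m)$ therefore holds among the $\widehat{\mathcal Z}^{\rm tot}_B(m)$. Theorem B follows. ∎
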